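\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,amsfonts}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem*{Remark}{Remark}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\T}{\mathcal{T}}

\begin{document}
\title{Torsion-free simple lattices in all products of two regular trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that for all $d_1,d_2\geq 3$, infinitely many finitely presented torsion-free simple groups act freely and cocompactly on the product $\T_{d_1}\times\T_{d_2}$ of two regular trees. We also construct a simple amalgam $F_2\ast_{F_k}F_2$ for every $k\geq 7$. Neither the degree $3$ nor the rank $2$ can be lowered. For $k=7$, the amalgam acts on $\T_3\times\T_6$ and is presented by $2$ generators and $5$ relations. The smallest earlier example of this kind, due to Radu, is an amalgam $F_3\ast_{F_{11}}F_3$ acting on $\T_4\times\T_5$, with $5$ generators and $10$ relations.
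\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}
Neumann (\cite{Neumann}) asked whether an amalgam of two finitely generated free groups over a subgroup of finite index can be simple. Burger-Mozes (\cite{BMII}) found such groups among the cocompact lattices in $\Aut(\T_{d_1})\times\Aut(\T_{d_2})$, where $\T_d$ is the $d$-regular tree and $d_1,d_2$ are large. Much smaller examples have since been obtained with the help of computers. Rattaggi (\cite{Rattaggi}) constructed a simple group $F_7\ast_{F_{73}}F_7$ acting on $\T_{12}\times\T_8$, where $F_k$ is the free group of rank $k$. Bondarenko-Kivva (\cite{BK}) reached $F_7\ast_{F_{49}}F_7$ on $\T_8\times\T_8$, and Radu (\cite{Radu}) reached $F_3\ast_{F_{11}}F_3$ on $\T_4\times\T_5$. Radu also found simple lattices for the degrees $(2n,2n+1)$ and $(6,4n)$, $n\geq2$, so that every $\T_d$ with $d\geq 4$ occurs as a factor. See \cite{Caprace} for a survey. To our knowledge, the rank $2$ and the degree $3$ have remained open.

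We settle both cases. Theorem~\ref{ThSimple} gives, for each $n\geq6$, an explicit simple group $\Omega_0=F_2\ast_{F_{n+1}}F_2$ acting on $\T_3\times\T_n$. For $n=6$ it has $2$ generators and $5$ relations (Corollary~\ref{CorPres}). Theorem~\ref{ThAll} gives infinitely many torsion-free simple cocompact lattices for \emph{every} pair of degrees $d_1,d_2\geq3$, in particular for $\T_3\times\T_3$. No computer is needed.

As in all the papers above, infinite quotients are excluded by a normal subgroup theorem, and finite quotients are controlled by a non-residually finite subgroup. This subgroup usually comes from a subcomplex spanned by at least three horizontal and three vertical generators. In degree $3$ such a subcomplex exhausts one of the trees, which destroys the local transitivity on the other. In Section~\ref{SectionSimple} we therefore let a small group of Radu act on a \emph{subdivided} trivalent tree inside $\T_3$. In Section~\ref{SectionGeneral} we give up edge-transitivity altogether. We regard both trees as buildings of large rank, and construct lattices which are Weyl-transitive on them.

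\section{Preliminaries}\label{SectionPrel}
The trees on which our groups act are locally finite, have no leaves and have infinitely many ends. Let $G$ act on such a tree $T$. We write $G_v$ for the stabilizer of a vertex $v$, and $G_v^{[k]}$ for the pointwise stabilizer of the $k$-ball around $v$. The \emph{local action} at $v$ is the group induced by $G_v$ on the neighbours of $v$. The action is \emph{non-discrete} if no $G_v^{[k]}$ acts trivially on $T$. A cocompact action has no proper invariant subtree. Hence, if $G$ is cocompact and $N\lhd G$ contains a hyperbolic element, then the subtree formed by the axes of the hyperbolic elements of $N$ is all of $T$.

A square complex is \emph{complete} if its edges are divided into horizontal and vertical ones, and each vertex link is the complete bipartite graph for this division. The universal cover of a connected complete square complex is a product of two trees (\cite{BMII,Wise}). If the complex is finite, its fundamental group is finitely presented and torsion-free.

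In Section~\ref{SectionSimple} we use groups generated by involutions, as in \cite{Radu,LLM}. Let $A,B$ be finite sets with at least three elements. For $x\in B$ and $a\in A$, let $\alpha_x\in\mathrm{Sym}(A)$ and $\beta_a\in\mathrm{Sym}(B)$ have order at most $2$, and suppose that
\begin{equation}\label{EqSupport}
\alpha_x(a)=a\quad\text{or}\quad\beta_a(x)=x\qquad\text{for all }(a,x)\in A\times B.
\end{equation}
We call
\[
\Gamma=\langle A\cup B\mid a^2=x^2=1,\ xa=\alpha_x(a)\beta_a(x)\quad(a\in A,\ x\in B)\rangle
\]
the corresponding \emph{$(|A|,|B|)$--group}. By \eqref{EqSupport}, its mixed relations have the forms $xax=a'$, $axa=x'$ and $ax=xa$, and each pair $(a,x)$ occurs in exactly one of them. So $\Gamma$ acts freely and transitively on the vertices of $\T_{|A|}\times\T_{|B|}$, see \cite[Section~3.1]{Radu}. The vertices of the \emph{horizontal} tree $\T_{|A|}$ are the cosets $g\langle B\rangle$, and they correspond bijectively to the reduced words $g$ in $A$. A generator $x\in B$ permutes the neighbours of the vertex $\langle B\rangle$ by $\alpha_x$. The \emph{vertical} tree is described in the same way.

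By \cite[Proposition~1.2]{BMII}, the action on one tree is non-discrete if and only if the action on the other is. In this case $\Gamma$ is called \emph{irreducible}. Following \cite{Rattaggi}, we write $\Gamma_0$ for the normal subgroup of index $4$ given by the words of even length both in $A$ and in $B$. It acts freely and cocompactly on the product, and preserves the bipartition of each tree.

For any group $G$, let $G^{\ast}$ be the intersection of its finite index subgroups. It consists of the elements killed by all homomorphisms to finite groups, so every homomorphism $H\to G$ maps $H^{\ast}$ into $G^{\ast}$. The idea of the next lemma goes back to \cite[Proposition~2.1]{BMII}, see also \cite{CM}.

\begin{Lemma}\label{LemmaNRF}
Let $G$ act cocompactly and non-discretely on a tree $T$, and let $M\lhd G$ act freely on the vertices.
\begin{enumerate}
\item Let $\phi$ be a homomorphism from $G$ to a finite group, and let $K\lhd G$ consist of the elements $g$ such that $\phi(g)$ centralizes $\phi(M)$. Then there are a vertex $v$ and an element of $K$ which lies in $G_v^{[1]}$ but not in $G_v^{[2]}$.
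\item If $M$ contains a hyperbolic element, then $G^{\ast}\neq1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $t\in M$ and $g\in G_v$ we have $gtg^{-1}v=gtv$. As $M$ acts freely, $g$ commutes with $t$ if and only if it fixes $tv$. In particular $t$ has only finitely many $G_v$-conjugates.

(1) Choose a finite set $S\subset M$ with $\phi(S)=\phi(M)$. The pointwise stabilizer of a large ball centralizes $S$, and so lies in $K$. By non-discreteness, some $g\in K$ fixes a $1$-ball but not all of $T$. There are then adjacent vertices $v,v'$ such that $g$ fixes the $1$-ball around $v$ but not the one around $v'$.

(2) Take representatives $(v,v')$ of the finitely many $G$-orbits of oriented edges. Each lies on an axis of $M$, so we can choose $t\in M$ such that $v'$ lies on the geodesic from $v$ to $tv$. If $G^{\ast}=1$, there is a $\phi$ as in (1) which, for every representative, is injective on the set of $G_v$-conjugates of $t$. Then $K\cap G_v$ commutes with $t$ and hence fixes $v'$. Since $K$ is normal, an element of $K$ which fixes any vertex fixes all its neighbours, and therefore all of $T$. This contradicts (1).
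\end{proof}

\section{The normal subgroup theorem of Bader-Shalom}\label{SectionNST}
We need the following extension of the normal subgroup theorem of Burger-Mozes, which we state only for totally disconnected groups.

\begin{Theorem}\label{NST}
(\cite[Theorem~1.1]{BS})
Let $H_1,H_2$ be non-discrete, compactly generated, totally disconnected locally compact groups in which every non-trivial closed normal subgroup is cocompact. Let $\Gamma<H_1\times H_2$ be a cocompact lattice with dense projections to both factors. Then every non-trivial normal subgroup of $\Gamma$ has finite index.
\end{Theorem}

A \emph{chamber tree} of rank $m\geq2$ and thickness $d\geq3$ is a tree whose two classes of vertices are called \emph{chambers} and \emph{panels}, with the following structure. Each panel has degree $d$ and carries a \emph{type} in $\{1,\dots,m\}$, and each chamber is joined to exactly one panel of each type. Two distinct chambers are \emph{$i$-adjacent} if they share their panel of type $i$. A \emph{gallery of type $(i_1,\dots,i_k)$} is a sequence of chambers $(C_0,\dots,C_k)$ in which $C_{j-1}$ is $i_j$-adjacent to $C_j$. We always require $i_j\neq i_{j+1}$, so any two chambers are joined by a unique gallery. A type-preserving action is \emph{Weyl-transitive} if it is transitive on the galleries of each type, including $k=0$.

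\begin{Theorem}\label{NSTspecial}
Let $T_1,T_2$ be chamber trees, and let $\Gamma<\Aut(T_1)\times\Aut(T_2)$ act freely and cocompactly on $T_1\times T_2$ and Weyl-transitively on each factor. Then $\Gamma$ acts faithfully on each factor. If $\Gamma^{\ast}\neq1$, then $\Gamma^{\ast}$ is simple and has finite index in $\Gamma$.
\end{Theorem}

\begin{proof}
Let $H$ be the closure of the projection of $\Gamma$ to one of the factors. It is compactly generated since it acts cocompactly, and non-discrete since a chamber stabilizer has arbitrarily large orbits. We claim that every non-trivial $N\lhd H$ is transitive on chambers, hence cocompact. This is a classical lemma of Tits (see \cite[Chapter~6]{AB}), whose proof we recall.

Call a type $i$ \emph{good} if some pair of $i$-adjacent chambers, and hence every such pair, lies in one $N$-orbit. Let $(C_0,\dots,C_k)$ be a gallery with $k\geq1$ and $C_k=gC_0$, $g\in N$. Some $h\in H$ fixes $C_0,\dots,C_{k-1}$ and moves $C_k$ to a third chamber of the last panel. Since $hC_k=hgh^{-1}C_0$, the last type of the gallery is good. In particular there is a good type $i$. Take $i$-adjacent chambers $C,gC$ with $g\in N$. If $j\neq i$ and $C'$ is $j$-adjacent to $C$, then $(C',C,gC,gC')$ is a gallery of type $(j,i,j)$. So all types are good, and the claim follows.

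By Theorem~\ref{NST}, every non-trivial normal subgroup of $\Gamma$ has finite index. The two projections have infinite image, so they are injective. Suppose now that $\Gamma^{\ast}\neq1$. Then $\Gamma^{\ast}$ has finite index.

Any two non-trivial normal subgroups $N,N'$ of $\Gamma^{\ast}$ intersect non-trivially. Indeed, otherwise they commute. Since the action on the product is free, $N$ contains an element which is hyperbolic on some $T_i$, and then the axes of $N$ cover $T_i$. An element $g\in N'$ acts on each of these axes by a translation. It preserves more than one line, so it is not hyperbolic, and all these translations are trivial. Thus $g$ fixes $T_i$, and $N'=1$, a contradiction.

Finally, let $1\neq N\lhd\Gamma^{\ast}$. The intersection of the finitely many $\Gamma$-conjugates of $N$ is non-trivial and normal in $\Gamma$. So $N$ has finite index in $\Gamma$, and $N=\Gamma^{\ast}$.
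\end{proof}

The barycentric subdivision of $\T_d$ is a chamber tree of rank $2$. Its chambers are the midpoints of the edges, and its types are given by the bipartition of $\T_d$. In this case Weyl-transitivity can be checked locally, by an argument in the spirit of Tutte (\cite{Tutte}) and Burger-Mozes (\cite[Chapter~3]{BMI}).

\begin{Lemma}\label{LemmaLocal}
Let $\Gamma$ be an irreducible $(|A|,|B|)$--group and $\T_d$ one of its two trees. Suppose that the local actions of $\Gamma_0$ on $\T_d$ are $S_3$ with $d=3$, or contain $A_d$ with $d\geq6$. Then $\Gamma_0$ is Weyl-transitive on the subdivision of $\T_d$.
\end{Lemma}

\begin{proof}
The group $G=\Gamma_0$ is non-discrete and transitive on each class of the bipartition. So it suffices to show that each $G_v$ is transitive on the $k$-sphere around $v$, for all $k\geq1$. This holds for $k=1$. Assume it for $k$.

If $G_v^{[k]}=G_v^{[k+1]}$, then the same holds at every vertex, since $\Gamma$ is vertex-transitive and normalizes $G$. The groups $G_u^{[k]}$ then coincide for all vertices $u$ and act trivially, which is impossible. Hence there is a geodesic $v=v_0,\dots,v_k$ such that $G_v^{[k]}$ acts non-trivially on the set $E$ of the $d-1$ neighbours of $v_k$ other than $v_{k-1}$. We have
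\[
G_{v_0}^{[k]}\lhd G_{v_1}^{[k-1]}\lhd\dots\lhd G_{v_{k-1}}^{[1]}\lhd G_{v_{k-1}}\cap G_{v_k}.
\]
The last group induces $S_2$ on $E$ if $d=3$, and $A_{d-1}$ or $S_{d-1}$ if $d\geq6$. Every non-trivial subnormal subgroup of these groups is transitive. So $G_v^{[k]}$ is transitive on $E$, and $G_v$ is transitive on the $(k+1)$-sphere.
\end{proof}

\section{The simple groups $\Omega_0$}\label{SectionSimple}
We start from a group of Radu, with renamed generators.

\begin{Example}
Let $\Delta$ be the $(3,3)$--group with $A=\{b,c,w\}$, $B=\{x,y,z\}$ and mixed relations
\[
xbx=c,\quad byb=z,\quad wxw=y,\quad cy=yc,\quad cz=zc,\quad wz=zw.
\]
\end{Example}

Radu proved that $\Delta$ is irreducible and non-residually finite (\cite[Proposition~5.4]{Radu}). Titz Mite-Witzel showed that $(bc)^4\in\Delta^{\ast}$ (\cite[Lemma~3.5]{TW}). We need a second element of $\Delta^{\ast}$, and derive both from irreducibility.

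\begin{Proposition}\label{PropDelta}
The elements $(bc)^4$ and $[(bc)^2,w]$ lie in $\Delta^{\ast}$.
\end{Proposition}

\begin{proof}
Put $\delta=bc$ and $V=\langle x,y,z\rangle$. For $v\in V$, let $\xi(v),\eta(v),\zeta(v)\in\{\pm1\}$ be $-1$ raised to the number of letters $x$, $y$, $z$ in $v$, respectively. The relations give
\[
x\delta=\delta^{-1}x,\quad y\delta=\delta z,\quad z\delta=\delta y,\qquad xw=wy,\quad yw=wx,\quad zw=wz.
\]
Thus $v\,\delta w=\delta^{\xi(v)}w\,\theta(v)$, where $\theta$ is the substitution $x\mapsto y\mapsto z\mapsto x$. It follows that
\begin{equation}\label{EqConj}
v\delta^2v^{-1}=\delta^{2\xi(v)},\qquad
v(\delta w)^3v^{-1}=\delta^{\xi(v)}w\,\delta^{\zeta(v)}w\,\delta^{\eta(v)}w .
\end{equation}
Let $M<\langle b,c,w\rangle$ be the kernel of the action of $\Delta$ on the vertical tree. It contains $\delta^2$ and $(\delta w)^3$, because all their $V$-conjugates lie in $\langle b,c,w\rangle$. It acts freely on the vertices of the horizontal tree.

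Let $\phi$ be a homomorphism from $\Delta$ to a finite group, and apply Lemma~\ref{LemmaNRF}(1) to the horizontal tree. After a conjugation, we get $v\in K\cap V$ which fixes the $1$-ball but not the $2$-ball around the vertex $V$. An element of $V$ fixes this $1$-ball exactly when $\xi$ takes the value $1$ on it. So $\xi(v)=1$, and $\xi$ takes the value $-1$ on one of the elements $bvb,cvc,wvw\in V$. Moving $b$ or $c$ through a vertical word does not change the number of letters $x$. Hence $\xi(bvb)=\xi(cvc)=1$, and $\eta(v)=\xi(wvw)=-1$.

We now compute in $\phi(\Delta)$. The element $wvw\in K$ both centralizes and inverts $\delta^2$, so $\delta^4=1$. The element $v$ centralizes $(\delta w)^3$, so \eqref{EqConj} gives $\delta w\delta=\delta^{\zeta(v)}w\delta^{-1}$. This says that $\delta^2=1$ or $\delta^2w=w\delta^{-2}$. In both cases $\delta^2$ commutes with $w$.
\end{proof}

\begin{Example}
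For $n\geq6$, let $\Omega=\Omega(n)$ be the $(3,n)$--group with $A=\{a,b,c\}$, $B=\{x_1,\dots,x_n\}$ and
\begin{gather*}
\alpha_{x_1}=(a,c),\qquad \alpha_{x_2}=(b,c),\qquad \alpha_{x_i}=1\quad(i\geq3),\\
\beta_a=(2,3)(4,5)(6,7)\cdots,\qquad \beta_b=(1,3)(5,6)(7,8)\cdots,\qquad \beta_c=(3,4).
\end{gather*}
Here $i$ stands for $x_i$, and only transpositions with both entries at most $n$ are taken. Condition \eqref{EqSupport} holds, since $\beta_a,\beta_c$ fix $1$ and $\beta_b,\beta_c$ fix $2$. Among the relations are
\begin{equation}\label{EqRel}
\begin{gathered}
x_1ax_1=c,\quad x_2cx_2=b,\quad x_3=bx_1b=ax_2a,\\
x_4=cx_3c,\quad x_5=ax_4a,\quad bx_4=x_4b,\quad cx_5=x_5c.
\end{gathered}
\end{equation}
\end{Example}

\begin{Theorem}\label{ThSimple}
For every $n\geq6$, the group $\Omega_0$ is finitely presented, torsion-free and simple. It decomposes as $F_2\ast_{F_{n+1}}F_2$, where $F_{n+1}$ has index $n$ in both factors.
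\end{Theorem}

\begin{proof}
The first two properties hold because $\Omega_0$ acts freely and cocompactly on $\T_3\times\T_n$. The involution $aca$ conjugates $x_2$ to $x_5$. It also commutes with $x_6$, since $c$ commutes with $ax_6a\in\{x_6,x_7\}$. So there is a homomorphism
\[
\Delta\to\Omega,\qquad (b,c,w,x,y,z)\mapsto(b,c,aca,x_2,x_5,x_6).
\]

We first exclude proper subgroups of finite index in $\Omega_0$. We compute in an arbitrary finite quotient of $\Omega$, and put $t=(bc)^2$. By Proposition~\ref{PropDelta}, $t^2=1$, so $t$ commutes with $b$ and $c$. By the same proposition, $t$ commutes with $aca$. From \eqref{EqRel} we get
\[
x_3=cx_4c=cb\,x_4\,bc=cbc\,x_3\,cbc=t\,x_1t .
\]
Since $x_5=ac\,x_3\,ca$ commutes with $c$, the element $x_3$ commutes with $cacac$. So does $t$, and hence so does $x_1$. But conjugation by $x_1$ interchanges $a$ and $c$. Therefore $cacac=acaca$, that is,
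\[
(ac)^5=1 .
\]
Now $t$ commutes with $ac=(aca\cdot c)^3$, and hence with $a$. So conjugation by $x_3=tx_1t$ also interchanges $a$ and $c$, and
\[
b=x_2cx_2=a\,x_3(aca)x_3\,a=acaca .
\]
Thus $1=(bc)^4=(ac)^{12}$. Together with $(ac)^5=1$, this gives $a=c$, and then $b=a$. It follows that $x_1$ commutes with $a,b,c$. All $x_i$ are conjugate under $\langle a,b,c\rangle$, so they are all equal. Hence $\Omega_0$ has trivial image. This shows that $\Omega^{\ast}=\Omega_0$, and therefore $(\Omega_0)^{\ast}=\Omega_0$.

Next we check the hypotheses of Lemma~\ref{LemmaLocal}. The vertical tree of $\Delta$ embeds equivariantly in that of $\Omega$, as the set of reduced words in $x_2,x_5,x_6$. Since $\Delta$ is irreducible, so is $\Omega$. The elements $x_1x_3$ and $x_2x_3$ show that the horizontal local action of $\Omega_0$ is $S_3$.

The group $P=\langle\beta_a,\beta_b,\beta_c\rangle$ is transitive, and contains $(3,4)$ and $\beta_b(3,4)\beta_b=(1,4)$. Consider the $P$-invariant equivalence relation ``$i=j$ or $(i,j)\in P$''. The class of $1$ contains $3$. Each generator of $P$ maps $1$ to $1$ or $3$, so it preserves this class. Hence there is only one class, and $P=S_n$. The vertical local action of $\Omega_0$ has index at most $2$ in $P$, so it contains $A_n$.

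By Lemma~\ref{LemmaLocal} and Theorem~\ref{NSTspecial}, the group $(\Omega_0)^{\ast}=\Omega_0$ is simple. Finally, $\Omega_0$ acts on $\T_n$ with a single edge as quotient, so it is the amalgam of two adjacent vertex stabilizers (\cite{Serre}). Both are conjugate in $\Omega$ to the group of even words in $a,b,c$, which is free of rank $2$. The edge stabilizer has index $n$ in each, and so has rank $n+1$.
\end{proof}

\begin{Corollary}\label{CorPres}
The group with generators $p,q,r,s$ and relations
\[
\begin{array}{lll}
p^3=r^3, & pqp=rsr, & pq^{-1}p=rs^{-1}r,\\[2pt]
qpq=s^3, & qp^{-2}q=sr^{-1}sr^{-1}s, &\\[2pt]
q^3=srs, & qp^{-1}qp^{-1}q=sr^{-2}s &
\end{array}
\]
is infinite, torsion-free and simple. It has a presentation with $2$ generators and $5$ relations.
\end{Corollary}

\begin{proof}
Take $n=6$. Apart from loops, the Schreier graph of $\langle a,b,c\rangle$ on $B$ is a tree. So the stabilizer of $x_4$ is the free product of eight groups of order $2$, one for each loop. They are generated by
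\[
b,\quad ababa,\quad abcba,\quad aca;\qquad cbabc,\quad cbcbc;\qquad cabac,\quad cacac .
\]
Conjugation by $x_4$ fixes the first four elements, and interchanges the two members of each remaining pair. The even words in this stabilizer form the edge group. It is freely generated by the seven products $gb$, where $g\neq b$ is in the list. Put $p=ab$, $q=cb$, $r=x_4px_4$ and $s=x_4qx_4$. Writing the seven products in both vertex groups $\langle p,q\rangle$ and $\langle r,s\rangle$ gives the stated presentation of $\Omega_0$. Two of the relations eliminate $p=q^{-1}s^3q^{-1}$ and $r=s^{-1}q^3s^{-1}$.
\end{proof}

\begin{Remark}
The rank $2$ is minimal in Neumann's question. If one factor is cyclic, then so is the other, and the amalgamated subgroup is central. An amalgam $F_2\ast_{F_k}F_2$ with $k\leq3$ has infinite abelianization. So the only values of $k$ which we leave open are $4$, $5$ and $6$.
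\end{Remark}

\section{Generalization to all degrees}\label{SectionGeneral}
Fix $d_1,d_2\geq3$ and $m\geq3$. We will twist the product of two finite graphs, using an analogue of condition \eqref{EqSupport}.

Call the elements of $\{0,\dots,d_1-1\}^m$ \emph{points}. A \emph{line of type $i$} is a set of $d_1$ points which differ only in the $i$-th coordinate. Let $X$ be the incidence graph of points and lines. Its edge $e=(x,i)$ starts at the point $o(e)=x$ and ends at the line $t(e)$ of type $i$ through $x$. Write $\mathbf u=(u,\dots,u)$, and let $X^{\circ}$ be the graph obtained by deleting the points $\mathbf 0,\mathbf 1$ and their edges. Every line contains at least two points of $X^{\circ}$. The graph $X^{\circ}$ is connected, because the coordinates of a point can be changed to $2$ one at a time. Define $Y$ and $Y^{\circ}$ in the same way from $d_2$.

\begin{Example}
For $u\in\{0,1\}$, choose a $(d_1-1)$-cycle $\sigma_u$ of $\{0,\dots,d_1-1\}$ and a $(d_2-1)$-cycle $\tau_u$ of $\{0,\dots,d_2-1\}$, both fixing $u$. Acting on the $i$-th coordinate, they give type-preserving automorphisms $\sigma_u^{(i)}$ of $X$ and $\tau_u^{(i)}$ of $Y$. To each edge $e$ of $X$ we attach $\beta_e\in\Aut(Y)$, and to each edge $f$ of $Y$ we attach $\alpha_f\in\Aut(X)$. They are trivial for edges of $X^{\circ}$ and $Y^{\circ}$, and otherwise
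\[
\beta_{(\mathbf 0,i)}=\tau_0^{(i)},\qquad \beta_{(\mathbf 1,i)}=\tau_1^{(i)},\qquad
\alpha_{(\mathbf 0,i)}=\sigma_1^{(i)},\qquad \alpha_{(\mathbf 1,i)}=\sigma_0^{(i)} .
\]
Let $Z$ be the square complex with the following cells, where $x,e$ run through the vertices and edges of $X$, and $y,f$ through those of $Y$:
\begin{itemize}
\item vertices $(x,y)$;
\item horizontal edges $(e,y)$, \emph{labelled} $e$, from $(o(e),y)$ to $(t(e),\beta_ey)$;
\item vertical edges $(x,f)$, \emph{labelled} $f$, from $(x,o(f))$ to $(\alpha_fx,t(f))$;
\item squares $[e,f]$ with bottom side $(e,o(f))$, left side $(o(e),f)$, top side $(e',t(f))$ and right side $(t(e),f')$, where $e'=\alpha_fe$ and $f'=\beta_ef$.
\end{itemize}
The construction is symmetric in $X$ and $Y$, up to interchanging the symbols $0$ and $1$ in $X$.
\end{Example}

\begin{Proposition}\label{PropWeyl}
The complex $Z$ is well defined, complete and connected. Its universal cover is a product $T_1\times T_2$ of chamber trees of rank $m$ and thickness $d_1$, $d_2$ respectively, and $\Gamma=\pi_1(Z)$ is Weyl-transitive on both.
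\end{Proposition}

\begin{proof}
\emph{Completeness.} For all $e,f$ we have $e'=e$ or $f'=f$. This needs to be checked only for $e=(\mathbf u,i)$ and $f=(\mathbf v,j)$ with $u,v\in\{0,1\}$. There $\beta_e$ fixes $f$ if $u=v$, and $\alpha_f$ fixes $e$ if $u\neq v$. It follows that
\begin{equation}\label{EqClose}
\alpha_{f'}e=e',\qquad \beta_{e'}f=f' .
\end{equation}
Indeed, the first equation is clear if $f'=f$. If $f'\neq f$, then $\beta_e$ moves both $f$ and $f'$, so both $\alpha_f$ and $\alpha_{f'}$ fix $e$. The second equation is symmetric.

By \eqref{EqClose}, the top and right sides of $[e,f]$ both end at $(t(e'),t(f'))$, so the square closes up. Its four corners carry the pairs of labels $(e,f)$, $(e,f')$, $(e',f)$ and $(e',f')$. Each of these depends bijectively on $(e,f)$; for the last one, use $(e',f')=(\alpha_{f'}e,f')$. The edges of $Z$ at $(x,y)$ correspond, by their labels, to the edges of $X$ at $x$ and of $Y$ at $y$. Hence all links are complete bipartite.

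\emph{Transitivity on chambers.} The vertical edges $(x,f)$ with $x$ a point form a covering graph of $Y$. Since $Y^{\circ}$ is connected and contains all lines, the monodromy group $F$ of this covering is generated by the elements $\sigma_u^{(i)}(\sigma_u^{(j)})^{-1}$ with $i\neq j$. So $F<P^m$, where $P=\langle\sigma_0,\sigma_1\rangle$ is $2$-transitive, and $F$ projects onto each factor. For distinct $i,j,k$ it contains
\[
\bigl[\sigma_0^{(i)}(\sigma_0^{(j)})^{-1},\ \sigma_1^{(i)}(\sigma_1^{(k)})^{-1}\bigr]=[\sigma_0,\sigma_1]^{(i)} .
\]
This element is non-trivial, as $\sigma_0$ moves the only fixed point of $\sigma_1$. Thus $F$ meets each factor in a non-trivial normal subgroup of $P$, and such a subgroup is transitive. So $F$ is transitive on points, the covering graph is connected, and $Z$ is connected.

The universal cover of $Z$ is therefore a product of trees $T_1\times T_2$. For each vertex $v$ of $T_2$, the labels define a covering $T_1\times\{v\}\to X$. Declare the vertices above points to be chambers, and those above lines of type $i$ to be panels of type $i$. This does not depend on $v$, because all $\alpha_f$ preserve types. So $T_1$ is a chamber tree on which $\Gamma$ preserves types. The $\Gamma$-orbits of chambers correspond to the components of the covering graph above, so there is only one.

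\emph{Transitivity on galleries.} Fix a type $i$. We construct a chamber $C$ and an element $g\in\Gamma_C$ with two properties:
\begin{itemize}
\item[(a)] for every gallery type not beginning with $i$, the element $g$ fixes some gallery of this type starting at $C$;
\item[(b)] $g$ permutes the $d_1-1$ chambers $i$-adjacent to $C$ in a single cycle.
\end{itemize}
Weyl-transitivity on $T_1$ then follows by induction on the length. Indeed, given two galleries of type $(i,i_2,\dots,i_l)$, we first move both final segments of type $(i_2,\dots,i_l)$ to the gallery provided by (a), and then apply a power of $g$. The same holds for $T_2$ by symmetry.

Choose $k\neq i$ and put $h=\tau_0^{-1}(1)\notin\{0,1\}$. Let $\gamma$ be the $8$-cycle in $Y$ through the four points with $i$-th coordinate in $\{0,h\}$, with $k$-th coordinate in $\{0,1\}$, and with all other coordinates equal to $1$. The cycles $\gamma$ and $\tau_0^{(j)}\gamma$, $j\neq i$, lie in $Y^{\circ}$. This is because their points have $i$-th coordinate different from $1$ and, as $m\geq3$, some non-zero coordinate. The cycle $\tau_0^{(i)}\gamma$ avoids $\mathbf 0$ and passes once through $\mathbf 1$, along the edges $(\mathbf 1,i)$ and $(\mathbf 1,k)$.

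Lift the closed vertical path $\{\mathbf 0\}\times\gamma$ to a path from $(C,v)$ to $(C,gv)$, where $g\in\Gamma_C$. Since $g$ preserves labels, it fixes a path $\pi$ of $T_1$ starting at $C$ if and only if $\pi\times\{v\}$ and $\pi\times\{gv\}$ have the same labels. For an edge $e$ of $X$ and a cycle $\gamma'$ in $Y^{\circ}$, the squares $[e,f]$ with $f$ in $\gamma'$ form an annulus. It joins $\{o(e)\}\times\gamma'$ to $\{t(e)\}\times\beta_e\gamma'$, and all its horizontal edges are labelled $e$.

By concatenating such annuli, we see that $g$ fixes every path $\pi$ whose labels begin with $(\mathbf 0,j)$, $j\neq i$, and then stay in $X^{\circ}$. Here the first annulus turns $\gamma$ into $\tau_0^{(j)}\gamma\subset Y^{\circ}$, and the others do not change this cycle. Since every line has at least two points in $X^{\circ}$, these paths include galleries of all types not beginning with $i$. This proves (a).

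The annulus for $e=(\mathbf 0,i)$ ends in the path $\{\ell\}\times\tau_0^{(i)}\gamma$, where $\ell$ is the line of type $i$ through $\mathbf 0$. By \eqref{EqClose}, crossing a vertical edge $(\ell,f')$ changes the labels of the adjacent horizontal edges by $\alpha_{f'}^{\pm1}$. So $g$ permutes the chambers of the $i$-panel of $C$ as $\bigl(\sigma_0^{(i)}(\sigma_0^{(k)})^{-1}\bigr)^{\pm1}$ permutes the points of $\ell$, that is, as $\sigma_0^{\pm1}$. This proves (b).
\end{proof}

\begin{Proposition}\label{PropVS}
The group $\Gamma^{\ast}$ is simple and has finite index in $\Gamma$.
\end{Proposition}

\begin{proof}
By Theorem~\ref{NSTspecial}, it suffices to show that $\Gamma^{\ast}\neq1$. Let $X'\subset X^{\circ}$ consist of the points whose last $m-2$ coordinates equal $2$, together with their lines of types $1$ and $2$. Let $\gamma$ be a cycle in $Y^{\circ}$, for example the one above. Then $Z$ contains the ordinary product $X'\times\gamma$. So a non-trivial element of $\Gamma$ fixes a lift $R\subset T_1$ of $X'$ pointwise. The infinite tree $R$ is a component of the subgraph of $T_1$ spanned by the chambers and the panels of types $1$ and $2$.

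Let $G$ be the stabilizer of $R$ in $\Gamma$, and $M\lhd G$ its pointwise stabilizer. The group $M$ is non-trivial and acts freely on $T_2$, so it contains a hyperbolic element. Any element of $\Gamma$ which maps a chamber of $R$ into $R$ lies in $G$. Hence $G$ acts cocompactly on $R\times T_2$. It therefore acts cocompactly on $T_2$, with infinite vertex stabilizers. This action is faithful by Theorem~\ref{NSTspecial}, so it is non-discrete. Lemma~\ref{LemmaNRF}(2) now gives $1\neq G^{\ast}<\Gamma^{\ast}$.
\end{proof}

\begin{Theorem}\label{ThAll}
For all $d_1,d_2\geq3$, the group $\Aut(\T_{d_1})\times\Aut(\T_{d_2})$ contains infinitely many pairwise non-isomorphic finitely presented torsion-free simple groups acting freely and cocompactly on $\T_{d_1}\times\T_{d_2}$.
\end{Theorem}

\begin{proof}
Take $m=2+l(d_1-2)(d_2-2)$ with $l\geq1$. A finite tree with $j$ inner vertices, all of degree $d$, has $2+j(d-2)$ leaves. So there is a finite tree with $m$ leaves whose inner vertices all have degree $d_1$. Number its leaves from $1$ to $m$. Replace the star of each chamber of $T_1$ by a copy of this tree, identifying the $i$-th leaf with the panel of type $i$. The result is $\T_{d_1}$, and the type-preserving action of $\Gamma$ carries over to it. The stabilizer of any point of the new tree fixes a chamber or a panel of $T_1$. Do the same for $T_2$.

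Then $\Gamma$ acts freely and cocompactly on $\T_{d_1}\times\T_{d_2}$. By Proposition~\ref{PropVS}, so does the simple group $\Gamma^{\ast}$, which is therefore finitely presented and torsion-free. Its Euler characteristic is $[\Gamma:\Gamma^{\ast}]\,\chi(Z)$, and
\[
\chi(Z)=\chi(X)\chi(Y)=\prod_{i=1}^{2}d_i^{\,m-1}\bigl(m(d_i-1)-d_i\bigr)
\]
tends to infinity with $l$. So infinitely many isomorphism types occur.
\end{proof}

\begin{Remark}
The range of degrees is best possible. A cocompact lattice with a factor $\T_2$ maps onto an infinite subgroup of the infinite dihedral group, so it is not simple. In contrast to Section~\ref{SectionSimple}, we have not determined the index $[\Gamma:\Gamma^{\ast}]$ here.
\end{Remark}

\begin{thebibliography}{99}
\bibitem{AB} P.~Abramenko, K.~S.~Brown, \emph{Buildings: theory and applications}, Graduate Texts in Mathematics 248, Springer, 2008.
\bibitem{BS} U.~Bader, Y.~Shalom, \emph{Factor and normal subgroup theorems for lattices in products of groups}, Invent. Math. \textbf{163} (2006), 415--454.
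\bibitem{BK} I.~Bondarenko, B.~Kivva, \emph{Automaton groups and complete square complexes}, arXiv:1707.00215.
\bibitem{BMI} M.~Burger, S.~Mozes, \emph{Groups acting on trees: from local to global structure}, Publ. Math. IH\'ES \textbf{92} (2000), 113--150.
\bibitem{BMII} M.~Burger, S.~Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES \textbf{92} (2000), 151--194.
\bibitem{Caprace} P.-E.~Caprace, \emph{Finite and infinite quotients of discrete and indiscrete groups}, Groups St Andrews 2017 in Birmingham, Cambridge Univ. Press, 2019, 16--69.
\bibitem{CM} P.-E.~Caprace, N.~Monod, \emph{A lattice in more than two Kac--Moody groups is arithmetic}, Israel J. Math. \textbf{190} (2012), 413--444.
\bibitem{LLM} N.~Lazarovich, I.~Levcovitz, A.~Margolis, \emph{Counting lattices in products of trees}, arXiv:2202.00378.
\bibitem{Neumann} P.~M.~Neumann, \emph{The SQ-universality of some finitely presented groups}, J. Austral. Math. Soc. \textbf{16} (1973), 1--6.
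\bibitem{Radu} N.~Radu, \emph{New simple lattices in products of trees and their projections}, with an appendix by P.-E.~Caprace, Canad. J. Math. \textbf{72} (2020); arXiv:1712.01091.
\bibitem{Rattaggi} D.~Rattaggi, \emph{A finitely presented torsion-free simple group}, J. Group Theory \textbf{10} (2007), 363--371.
\bibitem{Serre} J.-P.~Serre, \emph{Trees}, Springer, 1980.
\bibitem{TW} T.~Titz Mite, S.~Witzel, \emph{Non-residually finite $\tilde C_2$-lattices}, arXiv:2509.05054.
\bibitem{Tutte} W.~T.~Tutte, \emph{A family of cubical graphs}, Proc. Cambridge Philos. Soc. \textbf{43} (1947), 459--474.
\bibitem{Wise} D.~T.~Wise, \emph{Complete square complexes}, Comment. Math. Helv. \textbf{82} (2007), 683--724.
\end{thebibliography}

\end{document}
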